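\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\lra}{\longrightarrow}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qu}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

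\begin{document}
\title[Coherent systems on a general curve]{Coherent systems of arbitrary rank\\ on a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain necessary conditions, uniform in the rank, for the existence of semistable bundles and coherent systems of rank $n$ and degree $d$ with $k>n$ sections on a very general curve of large genus $g$. For $d\le n(g-1)$, Clifford's bound $k\le n+d/2$ improves to $k\le n+(1+o(1))d/\log g$. For slopes up to $(\frac12-\varepsilon)g$, we show that $k-n=O((d-n)/g)$, which is the correct order of magnitude. For slopes up to $g^{o(1)}$, we obtain the asymptotically sharp bound $k-n\le(1+o(1))(d-n)/g$. The proofs use hyperbolic geometry.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A coherent system of type $(n,d,k)$ on a curve consists of a vector bundle of rank $n$ and degree $d$ together with a $k$-dimensional space of sections. The basic problem of higher rank Brill-Noether theory is to decide for which types there exist semistable objects. The case $k>n$ is the hardest.

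On the projective line, this case was studied by Newstead and Teixidor i Bigas \cite{nt}; for elliptic curves, see \cite{lne}. In these genera the moduli spaces of stable systems have the expected dimension, so the Brill-Noether number must be non-negative. In higher genus this necessary condition fails, even on a general curve. There are many existence results (see \cite{te,bbn} and the survey \cite{n}), but much less is known about non-existence. Mercat's problem of finding the best upper bound for $k/n$ in terms of the slope $d/n$ \cite[Section 3]{n} is solved for slopes less than $2$. Beyond this, the best bounds known to us which are valid in all ranks on a general curve of large genus come from K3 surfaces \cite{fl}. They allow $k/n$ to be of order $g$ as soon as the slope is of order $g$.

Our purpose is to show that a very general curve satisfies much stronger bounds, with constants depending neither on the rank nor on the stability parameter $\alpha$. We solve Mercat's problem asymptotically for slopes up to $g^{o(1)}$, and up to a constant factor for slopes up to $(\frac12-\varepsilon)g$. For all slopes, we show that the Riemann-Roch value of $k/n$ can be exceeded by at most $(1+o(1))g/\log g$. We do not find the true order of magnitude for slopes between $g/2$ and $g-1$.

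The method is as follows. A generated coherent system defines a map to a Grassmannian, and hence a family of orthogonal projections $P_z$ indexed by the points of the curve. After passing to a suitable subsystem, the mean of $\frac1n\tr(P_zP_w)$ over all pairs of points can be made arbitrarily close to $n/k$. On the other hand, because the map is holomorphic, this function can decay with the hyperbolic distance from $z$ to $w$ only at a rate controlled by the slope. We compare these two facts on curves with a nearly optimal spectral gap and on arithmetic curves, and transfer the conclusions to the very general curve by degeneration.

Section \ref{pre} reviews earlier work, including the sources of the techniques we use, and section \ref{state} contains the statements. The algebraic reductions are in section \ref{red} and the basic inequality is in section \ref{basic}. We apply it in sections \ref{gap} and \ref{arith}. The proofs of Theorems \ref{t1}, \ref{t2} and \ref{t3} are completed in section \ref{small}.

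The ground field is $\CC$. Curves are smooth, connected and projective of genus at least $2$ unless otherwise stated. We write $K$ for the canonical bundle and $M_g$ for the moduli space of curves. Logarithms are natural.

\section{Review of known results}\label{pre}

\subsection{Definitions}
Let $(E,V)$ be a coherent system of type $(n,d,k)$ on a curve $C$ of genus $g$, so that $V\subset H^0(E)$ and $\dim V=k$. Throughout the paper we write
\begin{equation}\label{eq21}
\mu:=\frac dn,\qquad \lambda:=\frac kn,\qquad x:=\frac{\mu}{g-1}.
\end{equation}
For $\alpha\ge0$, the system is \emph{$\alpha$-semistable} if no subsystem has a larger value of $\mu+\alpha\lambda$ (see \cite{bgmn}). For $\alpha=0$ this says that $E$ is semistable, so our results include the case of a semistable bundle with $k=h^0(E)$. We define
\[\Phi_C(\mu):=\sup\left\{\left.\frac{h^0(E)}{\rk E}\,\right|\,E\mbox{ is semistable of slope}\le\mu\right\}.\]

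The system is \emph{generated} if $V\otimes\cO\to E$ is surjective. If $M$ is the kernel of this map, the quotient $V^*\otimes\cO\to M^*$ is called the \emph{dual span}.

\subsection{Upper bounds}
Clifford's theorem $k\le n+d/2$ holds for semistable bundles with $0\le\mu\le2g-2$ \cite[Theorem 2.1]{bgn}; for coherent systems, see \cite{ln}. For small slopes the sharp bound is known.

\begin{theorem}\label{t01}\cite{bgn,me}
If $E$ is semistable and $0<\mu<2$, then $h^0(E)\le n+\frac{d-n}g$.
\end{theorem}

For curves generating the Picard group of a K3 surface, Feyzbakhsh and Li \cite{fl} proved that semistable bundles with $0\le\mu\le g-1$ satisfy
\begin{equation}\label{eq22}
\lambda<1+\frac{g}{4(g-1)^2}\mu^2+\frac1g.
\end{equation}
By semicontinuity, the same holds on a very general curve. These results are quoted only for comparison.

\subsection{Existence}
The next proposition is a standard application of the dual span (see \cite{bbn} for much more precise results). We include the short proof.

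\begin{prop}\label{prop01}
If $C$ satisfies the classical Brill-Noether theorem and $\mu>1$, then
\[\Phi_C(\mu)\ge1+\frac{\mu-1}{g+\mu-1}.\]
\end{prop}
\begin{proof}
Let $n=\lceil g/(\mu-1)\rceil$ and let $L$ be a general line bundle of degree $g+n$. It is generated and $h^0(L)=n+1$. Its dual span $E$ has rank $n$ and slope $1+g/n\le\mu$, and $h^0(E)\ge n+1$, $h^0(E^*)=0$. It remains to check semistability. A quotient bundle $Q$ of rank $q<n$ is generated by $q+1$ sections, with kernel $\det Q^*$. Since $h^0(Q^*)=0$, dualising gives $h^0(\det Q)\ge q+1$. So $\deg Q\ge q+gq/(q+1)$ and the slope of $Q$ is at least $1+g/n$.
\end{proof}

\subsection{Hyperbolic geometry}
Give $C$ its metric of curvature $-1$, with area form $da$ and total area $4\pi(g-1)$. Let $\Delta$ be the Laplacian and let $\sigma(C)$ be the smallest positive eigenvalue of $-\Delta$. We need the following theorem of Hide and Magee.

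\begin{theorem}\label{t02}\cite[Corollary 1.3]{hm}, \cite[Corollary 1.2]{wzz}
\[\lim_{g\to\infty}\ \sup_{C\in M_g}\sigma(C)=\frac14.\]
\end{theorem}

Several ideas below come from earlier work. Bourguignon, Li and Yau \cite{bly} bounded the first eigenvalue using balanced maps to projective space. Arezzo, Ghigi and Loi \cite{agl} extended this to Grassmannians, using Gieseker's tensor \cite{gi} and Wang's balanced metrics \cite{wa}. Lemmas \ref{lem2} and \ref{lem4} are versions of the results of Gieseker and Wang, and Proposition \ref{prop3}(i) is essentially the inequality of \cite{agl}. Hwang and To \cite{ht} related gonality to the injectivity radius. Positivity of spectral expansions is used for holomorphic differentials in \cite{kmp}. The $L^2$ estimate in section \ref{arith} follows the method of Sarnak and Xue \cite{sx}, and the saving of $\log g$ parallels the trace formula bound for modular forms of weight one.

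\section{Statement of results and open questions}\label{state}

The term \emph{very general} excludes countably many proper closed subsets of $M_g$, specified in section \ref{red}. In the three theorems below, $C$ is a very general curve of genus $g$ and $(E,V)$ is a coherent system on $C$ of type $(n,d,k)$ with $k>n$ which is $\alpha$-semistable for some $\alpha\ge0$. \emph{All constants, including the lower bounds on $g$, are independent of $n$, $d$, $k$ and $\alpha$.}

The first theorem replaces the coefficient $\frac12$ in Clifford's theorem by one which tends to $0$.

\begin{theorem}\label{t1}
There is an absolute constant $A$ with the following property. Let $\varepsilon>0$, $g\ge g_0(\varepsilon)$ and $\mu\le g-1$. Then
\begin{itemize}
\item[(a)] $\displaystyle k\le n+(1+\varepsilon)\frac{d}{\log g}$;
\item[(b)] $k\le A\,n\,g^{\mu/(g-1)}$.
\end{itemize}
\end{theorem}

The second shows that Theorem \ref{t01} remains true, up to a constant factor, almost as far as slope $g/2$.

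\begin{theorem}\label{t2}
For every $\varepsilon>0$ there exist $B,\delta>0$ such that, for $g\ge g_0(\varepsilon)$,
\begin{itemize}
\item[(a)] if $\mu\le(\frac12-\varepsilon)g$, then $\displaystyle k\le n+B\,\frac{d-n}g$;
\item[(b)] if $\mu\le\delta g$, then $\displaystyle k\le n+(2+\varepsilon)\frac{d-n}g$.
\end{itemize}
\end{theorem}

In particular, $k/n$ is bounded independently of rank and genus in the range (a). At the upper end of this range, \eqref{eq22} gives a bound of about $g/16$. For smaller slopes we can reach the sharp constant.

\begin{theorem}\label{t3}
Let $0<\theta<1$, $\varepsilon>0$ and $g\ge g_0(\theta,\varepsilon)$. If $\mu\le g^\theta$, then
\[k\le n+\left(\frac1{1-\theta}+\varepsilon\right)\frac{d-n}g.\]
\end{theorem}

Together with the existence results, these theorems describe the Brill-Noether map as follows.

\begin{cor}\label{c1}
Let $C$ be very general of genus $g$ and let $g\to\infty$.
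\begin{itemize}
\item[(i)] If $\mu>1$ and $\log\mu=o(\log g)$, then
\[\Phi_C(\mu)=1+(1+o(1))\frac{\mu-1}g.\]
\item[(ii)] If $1<\mu\le(\frac12-\varepsilon)g$, then
\[\frac23\cdot\frac{\mu-1}g\le\Phi_C(\mu)-1\le B\,\frac{\mu-1}g.\]
\item[(iii)] Uniformly for $\mu\in\RR$,
\[0\le\Phi_C(\mu)-\max\{0,\mu-g+1\}\le(1+o(1))\frac g{\log g}.\]
\end{itemize}
\end{cor}

By (iii), the Brill-Noether map, rescaled by $1/g$, converges to the region given by Riemann-Roch. It also follows that the invariant $\operatorname{BN}_C$ of \cite{fklr} is at most $(1+o(1))g/\log g$ on a very general curve.

\begin{rem}\label{r1}\begin{em}
The Petri condition is not sufficient for Theorem \ref{t1}. A general curve of even genus on a K3 surface is a Petri curve, and it carries a semistable bundle of rank $2$ and slope $g-1$ with $\frac g2+2$ sections (see \cite{vo,fl}). Such a curve has $\Phi_C(g-1)>g/4$.
\end{em}\end{rem}

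Line bundles give $\Phi_C(g-1)\ge\lfloor\sqrt g\rfloor$, so a large gap remains at the centre of the map. We have not been able to answer the following questions.

\begin{qu}
Does Theorem \ref{t2}(a) hold for $\mu\le(1-\varepsilon)g$?
\end{qu}

\begin{qu}
Is there $c>0$ such that $\Phi_C(g-1)=O(g^{1-c})$ on a very general curve?
\end{qu}

\section{Reduction and specialisation}\label{red}

Let $V\otimes\cO\to E$ be a surjection onto a bundle of rank $n\ge1$, with $\dim V=k$. For a subspace $W\subset V$, let $E_W$ be the image of $W\otimes\cO$. We call the quotient \emph{section-semistable} if
\begin{equation}\label{eq41}
\rk E_W\ge\frac nk\dim W\quad\mbox{for all }W\subset V.
\end{equation}
This forces $V\to H^0(E)$ to be injective, so $(E,V)$ is a generated coherent system.

\begin{lem}\label{lem1}
Suppose that $(E,V)$ is $\alpha$-semistable for some $\alpha\ge0$ and that $k>0$. Then there is a section-semistable system on $C$ with invariants $\lambda'\ge\lambda$ and $0\le\mu'\le\mu$.
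\end{lem}
\begin{proof}
Choose $0\ne W\subset V$ maximising $\lambda':=\dim W/\rk E_W$. Then $(E_W,W)$ is section-semistable and $\lambda'\ge k/\rk E_V\ge\lambda$. Its slope $\mu'$ is non-negative because $E_W$ is generated. Finally $\mu'+\alpha\lambda'\le\mu+\alpha\lambda$, so $\mu'\le\mu$.
\end{proof}

Each of our theorems bounds $\lambda$ by an increasing function of $\mu$. It is therefore enough to prove the same inequalities for section-semistable systems with $k>n$.

\begin{lem}\label{lem2}
The quotient $V\otimes\cO\to E$ is section-semistable if and only if the induced tensor $T\in\Hom(\bigwedge^nV,H^0(\det E))$ is semistable for the action of $\SL(V)$.
\end{lem}
\begin{proof}
Take a basis $v_1,\dots,v_k$ of $V$ and integer weights $w_1\le\dots\le w_k$ with sum $0$. Let $r_i$ be the rank of the subsheaf generated by $v_1,\dots,v_i$. For a set $I$ of $n$ indices, summation by parts gives
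\[\sum_{i\in I}w_i=\sum_{i=1}^{k-1}(w_{i+1}-w_i)\left(\frac{in}k-|I\cap\{1,\dots,i\}|\right).\]
If $T(\bigwedge_{i\in I}v_i)\ne0$, then $|I\cap\{1,\dots,i\}|\le r_i$ for all $i$. The set of indices at which $r_i$ jumps is such an $I$, and it gives equality for all $i$. So the least weight occurring in $T$ is $\sum(w_{i+1}-w_i)(in/k-r_i)$. This is $\le0$ for all bases and weights if and only if \eqref{eq41} holds. Now apply the Hilbert-Mumford criterion.
\end{proof}

\begin{lem}\label{lem3}
If $(E,V)$ is section-semistable of type $(n,d,k)$ with $k>n$, then its dual span is section-semistable of type $(k-n,d,k)$.
\end{lem}
\begin{proof}
For $W\subset V$, the subsheaf of $M^*$ generated by $W^\perp\subset V^*$ has the same rank as the map $M\to(V/W)\otimes\cO$. This rank is
\[(k-n)-(\dim W-\rk E_W)\ge\frac{k-n}k(k-\dim W).\qedhere\]
\end{proof}

Let $Z(n,d,k)\subset M_g$ be the set of curves carrying a section-semistable system of type $(n,d,k)$. This set is constructible. Indeed, take a finite cover of $M_g$ carrying a family of curves, and consider the locally free quotients in the relative Quot scheme of $\cO^k$. By Lemma \ref{lem2}, the section-semistable ones form an open subscheme, whose image is $Z(n,d,k)$. We call $C$ \emph{very general} if it satisfies the classical Brill-Noether theorem and lies outside the closure of every $Z(n,d,k)$ which is not dense.

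\begin{prop}\label{prop1}
Suppose that a very general curve of genus $g$ carries a section-semistable system of type $(n,d,k)$. Then every curve $X$ of genus $h\le g$ carries a section-semistable system of type $(n,d',k)$ for some $d'\le d$.
\end{prop}
\begin{proof}
By hypothesis, $Z(n,d,k)$ contains a dense open subset of $M_g$. Take a stable curve of genus $g$ having $X$ as a component, and a smoothing $\cX$ of it over $R=\CC[[t]]$ whose generic fibre lies in this open subset. Write $\KK=\CC((t))$. After replacing $t$ by a root, the generic fibre carries a quotient $\cO^k\to E$ of rank $n$ and degree $d$ which is section-semistable over $\overline\KK$.

Let $\cR$ be the local ring of $\cX$ at the generic point of $X$. It is a discrete valuation ring with uniformiser $t$ and residue field $\CC(X)$, and this remains true when $t$ is replaced by a root. The quotient is given by an $n\times k$ matrix $N$ over the fraction field of $\cR$. Let $S$ be the $\KK$-span of the maximal minors $N_I$. The valuation of $\cR$ defines a norm on $S$, and $\KK$ is complete, so $S\cap\cR$ is an $R$-lattice in $S$. If $f_1,\dots,f_m$ is a basis of this lattice, the residues of the $f_j$ in $\CC(X)$ are linearly independent over $\CC$. Write
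\[N_I=\sum_jT_{I,j}f_j,\qquad T_{I,j}\in\KK.\]

By Lemma \ref{lem2}, whose proof is valid over $\overline\KK$, the tensor $T=(T_{I,j})$ is semistable. We apply semistable reduction in geometric invariant theory \cite[Lemma 5.3]{mu}: after replacing $t$ by a further root, acting by an element of $\SL_k(\KK)$ and multiplying by a scalar, $T$ has coordinates in $R$ and its reduction $\overline T$ modulo $t$ is semistable. Make the corresponding changes to $N$. Then all the $N_I$ lie in $\cR$ and at least one is a unit.

Multiply $N$ on the left by the inverse of the corresponding submatrix. This divides all the minors by the same unit, and by Cramer's rule the entries of $N$ now lie in $\cR$. The reduction of $N$ has rank $n$ over $\CC(X)$. It defines a morphism from $X$ to the Grassmannian $\Gr$ of $n$-dimensional quotients of $\CC^k$, that is, a quotient $\cO_X^k\to E'$. The tensor of this quotient is $\overline T$ followed by an injective linear map $\CC^m\to H^0(\det E')$. So the quotient is section-semistable by Lemma \ref{lem2}.

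Finally, take the closure in $\cX\times\Gr$ of the graph of the morphism defined on the generic fibre. It is flat and projective over $R$, and its special fibre has the graph of $X\to\Gr$ as a component. The Pl\"ucker line bundle has total degree $d$ on the special fibre and non-negative degree on every component. Hence $\deg E'\le d$.
\end{proof}

\section{The basic inequality}\label{basic}

In this section $C$ is any curve and $(E,V)$ is a generated system of type $(n,d,k)$. Let $\nu$ be the hyperbolic area, normalised to have total mass $1$. Given a Hermitian inner product on $V$, let $P_z$ be the orthogonal projection whose kernel is that of $V\to E_z$. We put
\[G(z,w):=\frac1n\tr(P_zP_w)\in[0,1].\]
In an orthonormal basis of $V$ and a local frame of $E$, evaluation is a holomorphic $n\times k$ matrix $N(z)$ of rank $n$, and $P_z=N^*(NN^*)^{-1}N$.

\begin{lem}\label{lem4}
If $(E,V)$ is section-semistable, then the infimum of $\iint G\,d\nu\,d\nu$ over all inner products on $V$ is $1/\lambda$.
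\end{lem}
\begin{proof}
Put $Y=\int P_z\,d\nu-\frac nk\operatorname{id}_V$. This is Hermitian of trace $0$, so
\[\iint G\,d\nu\,d\nu=\frac nk+\frac1n\tr(Y^2).\]
We must show that $Y$ can be made arbitrarily small.

Fix an inner product on $V$ and a Hermitian metric on $\det E$. For $q\in\SL(V)$, let $T_q=T\circ\bigwedge^nq$, and let $T_q(z):\bigwedge^nV\to\det E_z$ be its value at $z$, which is non-zero. Consider the smooth function
\[f(q):=\int_C\log|T_q(z)|^2\,d\nu(z).\]
For $0\ne s\in H^0(\det E)$, the distribution $\Delta\log|s|^2$ is bounded below independently of $s$. Green's formula therefore gives a constant $c_0$ with
\[\int_C\log|s|^2\,d\nu\ge\log\sup_C|s|^2-c_0.\]
By Lemma \ref{lem2}, the tensors $T_q$ are bounded away from $0$. Applying the last inequality to the largest coordinate of $T_q$, we see that $f$ is bounded below.

By the Cauchy-Binet formula, $|T_q(z)|^2$ is $\det(Nqq^*N^*)$ times a factor independent of $q$. Let $Y_q$ be the operator $Y$ formed with $Nq$ in place of $N$. Differentiating gives
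\[\frac{d}{dt}f(qe^{tY_q})\Big|_{t=0}=2\tr(Y_q^2).\]
A smooth function which is bounded below on a complete Riemannian manifold has points where its gradient is arbitrarily small. Using a left-invariant metric on $\SL(V)$, we conclude that $\inf_q\tr(Y_q^2)=0$. Replacing $N$ by $Nq$ amounts to changing the inner product, so the lemma follows.
\end{proof}

It is convenient to measure a hyperbolic distance $r$ by
\[u=\cosh^2(r/2).\]
A disc of radius $r$ in the hyperbolic plane $\HH$ has circumference $2\pi\sinh r$ and area $2\pi(\cosh r-1)=4\pi(u-1)$. For a function $F$ on $C\times C$, let $\langle F\rangle_u$ be the mean of $F(z,w)$, where $w$ has distribution $\nu$ and $z$ is the endpoint of a geodesic of length $r$ leaving $w$ in a uniformly distributed direction. Since the geodesic flow preserves volume, $z$ also has distribution $\nu$.

\begin{prop}\label{prop2}
For every inner product on $V$ and every $u\ge1$,
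\[\langle\log G\rangle_u\ge-x\log u,\]
where $x=\mu/(g-1)$. Consequently
\begin{equation}\label{eq51}
\langle G\rangle_u\ge u^{-x}\quad\mbox{and}\quad\langle\sqrt G\rangle_u\ge u^{-x/2}.
\end{equation}
\end{prop}
\begin{proof}
Pull back to $\HH$ and trivialise $E$ there, so that $N(z)$ is defined on all of $\HH$. Put $\phi=\log\det(NN^*)$. The form $\frac1{4\pi}\Delta\phi\,da$ descends to $C$, where it is the Chern form of the quotient metric on $\det E$. Thus
\begin{equation}\label{eq52}
\int_C\Delta\phi\,d\nu=\frac d{g-1}=nx.
\end{equation}

Let $Q=(NN^*)^{-1/2}N$, so that $P_z=Q(z)^*Q(z)$. Then $G(z,w)$ is the arithmetic mean of the squares of the singular values of the $n\times n$ matrix $Q(z)Q(w)^*$. Comparing with their geometric mean, we obtain
\[n\log G(z,w)\ge\log|\det(N(z)N(w)^*)|^2-\phi(z)-\phi(w).\]
The first term on the right is subharmonic in $z$ and equals $2\phi(w)$ at $z=w$. So the mean of $n\log G(\cdot,w)$ over the circle of radius $r$ about $w$ is at least $\phi(w)$ minus the mean of $\phi$ over this circle. By the divergence theorem, this difference is
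\[-\int_0^r\frac1{2\pi\sinh t}\left(\int_{D(w,t)}\Delta\phi\,da\right)dt,\]
where $D(w,t)$ is the disc of radius $t$ about $w$. Now average over $w\in C$. By \eqref{eq52}, the inner integral has mean $2\pi(\cosh t-1)nx$. Therefore
\[\langle\log G\rangle_u\ge-x\int_0^r\tanh(t/2)\,dt=-x\log u.\]
The inequalities \eqref{eq51} follow from the convexity of the exponential.
\end{proof}

\section{Bounds from the spectral gap}\label{gap}

On a curve with a large spectral gap, $\langle G\rangle_u$ converges rapidly to the mean of $G$. If $x$ is small, this conflicts with \eqref{eq51} unless that mean is large.

\begin{prop}\label{prop3}
Suppose that $\sigma(C)\ge s(1-s)$ with $0<s\le\frac12$ and that $(E,V)$ is section-semistable. Then
\begin{itemize}
\item[(i)] $x\ge s(1-s)\left(1-\frac1\lambda\right)$;
\item[(ii)] if $x\le s-\eta$ with $\eta>0$, then $\lambda\le2e^{1/\eta^2}$.
\end{itemize}
\end{prop}
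\begin{proof}
Let $\psi_0=1,\psi_1,\dots$ be a real orthonormal basis of $L^2(\nu)$ with $-\Delta\psi_j=s_j(1-s_j)\psi_j$. Here $s_0=0$, and $s_j\in[s,\frac12]\cup(\frac12+i\RR)$ for $j\ge1$. Averaging over circles of radius $r$ multiplies $\psi_j$ by the spherical function $\varphi_{s_j}(u)$, where
\[\varphi_\zeta(u)=\frac1{2\pi}\int_0^{2\pi}\left(\frac{1-\rho^2}{|1-\rho e^{it}|^2}\right)^\zeta dt,\qquad\rho=\tanh(r/2).\]
We have $|\varphi_\zeta|\le\varphi_{\operatorname{Re}\zeta}$. For real $\zeta$, the function $\varphi_\zeta(u)$ is convex in $\zeta$ and invariant under $\zeta\mapsto1-\zeta$, so it is non-increasing on $[0,\frac12]$. Hence $|\varphi_{s_j}|\le\varphi_s$ for $j\ge1$.

Expand $P_z=\sum_j\psi_j(z)\Pi_j$ with $\Pi_j$ Hermitian, and put $a_j=\frac1n\tr(\Pi_j^2)\ge0$. Then $\sum a_j=1$, $a_0=\iint G\,d\nu\,d\nu$ and
\[\langle G\rangle_u=\sum_ja_j\varphi_{s_j}(u)\le a_0+(1-a_0)\varphi_s(u).\]
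By \eqref{eq51} and Lemma \ref{lem4}, it follows that
\begin{equation}\label{eq61}
u^{-x}\le\frac1\lambda+\left(1-\frac1\lambda\right)\varphi_s(u)\quad\mbox{for all }u\ge1.
\end{equation}

Since $1-\rho^2=1/u$, Parseval's identity for $(1-\rho e^{it})^{-s}$ gives
\[\varphi_s(u)=u^{-s}\sum_{j\ge0}\left(\frac{s(s+1)\cdots(s+j-1)}{j!}\right)^2\left(1-\frac1u\right)^j.\]
In particular $\varphi_s(1)=1$ and $\varphi_s'(1)=-s(1-s)$. Differentiating \eqref{eq61} at $u=1$ proves (i).

For $j\ge1$, the coefficient of $(1-1/u)^j$ in the sum is at most
\[\prod_{i=1}^j\left(\frac{2i-1}{2i}\right)^2\le\prod_{i=1}^j\frac{2i-1}{2i+1}<\frac1{2j}.\]
So $\varphi_s(u)\le u^{-s}(1+\frac12\log u)$. In (ii) we have $\eta\le\frac12$. Taking $\log u=2/\eta^2$, we get
\[u^\eta=e^{2/\eta}\ge2+\frac2{\eta^2}=2\left(1+\tfrac12\log u\right).\]
Hence $\varphi_s(u)\le\frac12u^{\eta-s}\le\frac12u^{-x}$. Now \eqref{eq61} gives $\lambda\le2u^x\le2e^{1/\eta^2}$.
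\end{proof}

\begin{cor}\label{c2}
Let $0<\eta\le\frac1{10}$ and put $L(\eta)=2e^{1/\eta^2}$. If $C$ is very general of genus $g\ge g_0(\eta)$ and $(E,V)$ is section-semistable, then
\begin{itemize}
\item[(i)] $x\ge\frac15\left(1-\frac1\lambda\right)$;
\item[(ii)] if $x\le\frac12-2\eta$, then $\lambda\le L(\eta)$.
\end{itemize}
\end{cor}
\begin{proof}
Put $s=\frac12-\eta$, so that $\frac15<s(1-s)<\frac14$. By Theorem \ref{t02}, for large $g$ there is a curve $X$ of genus $g$ with $\sigma(X)\ge s(1-s)$. By Proposition \ref{prop1}, $X$ carries a section-semistable system with the same $\lambda$ and no larger $x$. Apply Proposition \ref{prop3} to this system.
\end{proof}

\section{Bounds from arithmetic curves}\label{arith}

For larger slopes, we integrate \eqref{eq51} over a disc whose area is nearly that of the curve. We need curves on which such a disc does not overlap itself too much.

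For $0\le\xi\le2$ and $U\ge2$, put $\kappa(u)=u^{-\xi/2}$ for $1\le u\le U$ and $\kappa(u)=0$ for $u>U$. Let
\[I:=\int_1^Uu^{-\xi}\,du.\]
For $z,w\in\HH$, write $u(z,w)=\cosh^2(\frac12\dist(z,w))$ and $\kappa(z,w)=\kappa(u(z,w))$. For a curve $X=\Gamma\backslash\HH$, define a function on $X\times X$ by
\[H_X(z,w):=\sum_{\gamma\in\Gamma}\kappa(z,\gamma w).\]

\begin{lem}\label{lem5}
There exist an integer $b\ge1$ and a constant $c>0$ with the following property. For every sufficiently large prime $p$, there is a curve $X_p$ of genus $h=b(p+1)+1$ such that
\[\iint H_{X_p}^2\,d\nu\,d\nu\le\frac{I\,(h-1+cU)}{(h-1)^2}\]
whenever $0\le\xi\le2$ and $2\le U\le p/5$.
\end{lem}
\begin{proof}
Fix a maximal order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Gamma_0$ be a torsion-free subgroup of finite index in its group of units of norm $1$. We use the following standard facts (see \cite{voight}). The group $\Gamma_0$ is a cocompact lattice in $\SL_2(\RR)$, and all its elements other than $1$ are hyperbolic with integer trace. By strong approximation, for all large $p$, reduction modulo $p$ gives a surjection $\Gamma_0\to\SL_2(\FF_p)$ compatible with traces.

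Let $b+1$ be the genus of $X_0=\Gamma_0\backslash\HH$. Let $\Gamma\subset\Gamma_0$ be the stabiliser of a point of $\PP^1(\FF_p)$. It has index $p+1$, so $X_p:=\Gamma\backslash\HH$ has genus $h$.

Put $J(w,w')=\int_\HH\kappa(z,w)\kappa(z,w')\,da(z)$ and let $\mathcal D$ be a fundamental domain for $\Gamma_0$. We unfold the integral over $z$, and then write a fundamental domain for $\Gamma$ as a union of $p+1$ translates of $\mathcal D$. This gives
\begin{equation}\label{eq71}
\begin{split}
\iint H_{X_p}^2\,da\,da&=\int_{X_p}\sum_{\gamma\in\Gamma}J(w,\gamma w)\,da(w)\\
&=\sum_{\gamma\in\Gamma_0}\fix(\gamma)\int_{\mathcal D}J(w,\gamma w)\,da(w),
\end{split}
\end{equation}
where $\fix(\gamma)$ is the number of fixed points of $\gamma$ on $\PP^1(\FF_p)$. Since $J(w,w)=4\pi I$, the term $\gamma=1$ equals $(4\pi)^2(h-1)I$.

Suppose that $\gamma\ne1$ and $J(w,\gamma w)\ne0$. Write $U=\cosh^2(r/2)$. The translation length of $\gamma$ is at most $2r$, so
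\[2<|\tr\gamma|\le2\cosh r=4U-2<p-2.\]
Thus $\gamma\not\equiv\pm1\bmod p$, and $\fix(\gamma)\le2$. By the same unfolding on $X_0$, the terms with $\gamma\ne1$ in \eqref{eq71} contribute at most $2\iint H_{X_0}^2\,da\,da$.

Comparing areas of discs gives a constant $c_1$ such that, for all $z,w$ and $v\ge1$, at most $c_1v$ elements $\gamma\in\Gamma_0$ satisfy $u(z,\gamma w)\le v$. Now $\kappa$ is non-increasing, $\kappa(1)=1$ and $\int_1^U\kappa\,du\ge\frac12$. So
\[H_{X_0}\le c_1\left(1+\int_1^U\kappa\,du\right)\le3c_1\int_1^U\kappa\,du\le3c_1\sqrt{UI}.\]
Dividing \eqref{eq71} by $(4\pi(h-1))^2$, we obtain the lemma with $c=18b^2c_1^2$.
\end{proof}

\begin{prop}\label{prop4}
With the notation of Lemma \ref{lem5}, every section-semistable system on $X_p$ of slope at most $\xi(h-1)$ satisfies
\[\lambda\le\frac{h-1+cU}I.\]
\end{prop}
\begin{proof}
Unfolding and using \eqref{eq51}, we have
\[\iint H_{X_p}\sqrt G\,d\nu\,d\nu=\frac1{h-1}\int_1^U\kappa(u)\langle\sqrt G\rangle_u\,du\ge\frac I{h-1}.\]
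The Cauchy-Schwarz inequality and Lemma \ref{lem5} give
\[\iint G\,d\nu\,d\nu\ge\frac I{h-1+cU}.\]
This holds for every inner product, so the result follows from Lemma \ref{lem4}.
\end{proof}

\begin{cor}\label{c3}
There is an absolute constant $A$ with the following property. Let $\eta>0$, let $C$ be very general of genus $g\ge g_0(\eta)$ and let $(E,V)$ be section-semistable with $x\le1$. Then
\begin{itemize}
\item[(i)] $\lambda\le Ag^x$;
\item[(ii)] $\lambda\le(1+\eta)\frac{g-1}{\log g}$.
\end{itemize}
Moreover $\Phi_C(g-1)\le(1+\eta)\frac{g-1}{\log g}$.
\end{cor}
\begin{proof}
By the prime number theorem with its classical error term, for large $g$ there is a prime $p$ such that the genus $h$ of $X_p$ satisfies
\[(g-1)\left(1-\frac1{(\log g)^2}\right)\le h-1\le g-1.\]
Put $\xi=x+2/(\log g)^2$. For large $g$, we have $\xi\le2$ and $\mu\le\xi(h-1)$. Also $u^{-\xi}\ge e^{-2/\log g}u^{-x}$ for $1\le u\le g$. Propositions \ref{prop1} and \ref{prop4} therefore give
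\[\lambda\le e^{2/\log g}\,\frac{g-1+cU}{\int_1^Uu^{-x}\,du}\quad\mbox{for }2\le U\le\frac p5.\]
For (i), take $U=p/5$. This lies between $g/(6b)$ and $g$, and the integral is at least $(U-1)g^{-x}$. For (ii), take $U=g/\log g$. The integral is then at least $\log g-\log\log g$. The last assertion follows from (ii) and Lemma \ref{lem1}.
\end{proof}

\section{Small slopes and proofs of the theorems}\label{small}

The dual span of a system with $\lambda$ close to $1$ has many sections compared with its rank. This is the situation in which our bounds are strongest, and it is how we obtain a sharp constant. We need one further lemma, valid on any curve.

\begin{lem}\label{lem6}
If $(E,V)$ is section-semistable, then
\[\lambda\le\max\{0,\mu-g+1\}+\Phi_C(g-1).\]
\end{lem}
\begin{proof}
Let $Q=E/E'$ be the Harder-Narasimhan quotient of $E$ of least slope. By \eqref{eq41}, $\dim(V\cap H^0(E'))\le\lambda\rk E'$, so $h^0(Q)\ge\lambda\rk Q$. If $Q$ has slope at most $g-1$, it follows that $\lambda\le\Phi_C(g-1)$. Otherwise, every Harder-Narasimhan factor $F$ of $E$ has slope greater than $g-1$, and
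\[h^1(F)=h^0(F^*\otimes K)\le\Phi_C(g-1)\rk F.\]
Then $h^1(E)\le n\Phi_C(g-1)$, and Riemann-Roch gives the result.
\end{proof}

In proving the three theorems, we may assume by Lemma \ref{lem1} that $(E,V)$ is section-semistable with $m:=k-n>0$. By Lemma \ref{lem3}, its dual span is section-semistable of type $(m,d,k)$. For the dual span, the invariants $\lambda$ and $x$ of \eqref{eq21} become $k/m$ and
\[y:=\frac d{m(g-1)}=\frac{nx}m.\]
For large $g$, Corollary \ref{c2}(i) gives
\begin{equation}\label{eq81}
x\ge\frac m{5k},\qquad y\ge\frac n{5k},\qquad x+y\ge\frac15.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $\eta$ with $0<2\eta<1-\theta$. It is enough to show that, for $g\ge g_0(\theta,\eta)$,
\begin{equation}\label{eq82}
d-n\ge(1-\theta-2\eta)gm.
\end{equation}
By Corollary \ref{c3}, we may assume that $\Phi_C(g-1)\le\eta g/2$.

Suppose first that $y\ge1$. Lemma \ref{lem6}, applied to the dual span, gives
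\[n+m\le d-m(g-1)+\frac{\eta gm}2.\]
So $d-n\ge(1-\frac\eta2)gm$, which implies \eqref{eq82}.

Now suppose that $y<1$. Lemma \ref{lem6} and Corollary \ref{c3}(i), applied to the dual span, give
\begin{equation}\label{eq83}
\frac nm<\frac km\le\min\left\{\frac{\eta g}2,\ Ag^y\right\}.
\end{equation}
Since $x\le g^\theta/(g-1)$, it follows from \eqref{eq81} that $y\ge\frac16$ for large $g$. Hence
\[g^\theta\ge\mu=y(g-1)\frac mn\ge\frac{g-1}{6A}\,g^{-y}.\]
For large $g$, this forces $y\ge1-\theta-\eta$. Using \eqref{eq83} again, we obtain
\[\frac{d-n}m\ge(1-\theta-\eta)(g-1)-\frac{\eta g}2.\]
This implies \eqref{eq82} once $g\ge2/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We may assume that $\varepsilon\le\frac25$. If $\mu\le g^{1/4}$, Theorem \ref{t3} gives $m\le2(d-n)/g$ for large $g$, which is enough for both parts. If $\mu>g^{1/4}$, then
\[m=\frac d{y(g-1)}\le\frac{1+o(1)}y\cdot\frac{d-n}g,\]
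where the $o(1)$ depends only on $g$. So we need only a lower bound for $y$.

(a) Take $\eta=\varepsilon/4$. For large $g$, we have $x\le\frac12-2\eta$, so $\lambda\le L(\eta)$ by Corollary \ref{c2}(ii). By \eqref{eq81}, $y\ge1/(5L(\eta))$. We can therefore take $B=6L(\eta)$.

(b) Choose $0<\eta\le\frac1{10}$ with $(\frac12-2\eta)^{-1}<2+\varepsilon$, and then $\delta>0$ with $10\delta L(\eta)<1$. If $\mu\le\delta g$, then $m/k\le5x\le10\delta$ by \eqref{eq81}. So $k/m>L(\eta)$. Corollary \ref{c2}(ii), applied to the dual span, now gives $y>\frac12-2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Part (b) is Corollary \ref{c3}(i). For (a), choose $0<\eta<\frac12$ with $\frac{1+\eta}{1-\eta}\le1+\varepsilon$ and let $g$ be large. If $\mu\le g/4$, Theorem \ref{t2}(a) gives $\lambda-1\le B\mu/g\le\mu/\log g$. If $g/4<\mu\le(1-\eta)(g-1)$, part (b) gives $\lambda\le Ag^{1-\eta}\le\mu/\log g$. In the remaining range, Corollary \ref{c3}(ii) gives
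\[\lambda\le(1+\eta)\frac{g-1}{\log g}\le(1+\varepsilon)\frac\mu{\log g}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The lower bounds in (i) and (ii) follow from Proposition \ref{prop01}. The upper bounds follow from Theorem \ref{t3}, with $\theta$ arbitrarily small, and from Theorem \ref{t2}(a). In (iii), the lower bound follows from Riemann-Roch, since there are semistable bundles of every rational slope. By Riemann-Roch and Serre duality,
\[\Phi_C(\mu)\le\max\{0,\mu-g+1\}+\Phi_C(g-1),\]
so the upper bound follows from Corollary \ref{c3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agl} C. Arezzo, A. Ghigi and A. Loi, \emph{Stable bundles and the first eigenvalue of the Laplacian}, J. Geom. Anal. 17 (2007), 375--386.

\bibitem{bbn} U. N. Bhosle, L. Brambila-Paz and P. E. Newstead, \emph{On coherent systems of type $(n,d,n+1)$ on Petri curves}, Manuscripta Math. 126 (2008), 409--441.

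\bibitem{bly} J.-P. Bourguignon, P. Li and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994), 199--207.

\bibitem{bgmn} S. B. Bradlow, O. Garc\'{\i}a-Prada, V. Mu\~noz and P. E. Newstead, \emph{Coherent systems and Brill-Noether theory}, Internat. J. Math. 14 (2003), 683--733.

\bibitem{bgn} L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, \emph{Geography of Brill-Noether loci for small slopes}, J. Algebraic Geom. 6 (1997), 645--669.

\bibitem{fklr} S. Feyzbakhsh, N. Koseki, Z. Liu and N. Rekuski, \emph{Stability conditions on Calabi-Yau threefolds via Brill-Noether theory of curves}, arXiv:2509.24990.

\bibitem{fl} S. Feyzbakhsh and C. Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. (N.S.) 27 (2021), article 48.

\bibitem{gi} D. Gieseker, \emph{On the moduli of vector bundles on an algebraic surface}, Ann. of Math. 106 (1977), 45--60.

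\bibitem{hm} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023), 791--824.

\bibitem{ht} J.-M. Hwang and W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. 134 (2012), 259--283.

\bibitem{kmp} P. Kravchuk, D. Maz\'a\v{c} and S. Pal, \emph{Automorphic spectra and the conformal bootstrap}, arXiv:2111.12716.

\bibitem{lne} H. Lange and P. E. Newstead, \emph{Coherent systems on elliptic curves}, Internat. J. Math. 16 (2005), 787--805.

\bibitem{ln} H. Lange and P. E. Newstead, \emph{Clifford's theorem for coherent systems}, Arch. Math. 90 (2008), 209--216.

\bibitem{me} V. Mercat, \emph{Le probl\`eme de Brill-Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. 506 (1999), 1--41.

\bibitem{mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977), 39--110.

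\bibitem{n} P. E. Newstead, \emph{Higher rank Brill-Noether theory and coherent systems: open questions}, arXiv:2108.08169.

\bibitem{nt} P. E. Newstead and M. Teixidor i Bigas, \emph{Coherent systems on the projective line}, arXiv preprint, January 2020.

\bibitem{sx} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem{te} M. Teixidor i Bigas, \emph{Brill-Noether theory for stable vector bundles}, Duke Math. J. 62 (1991), 385--400.

\bibitem{voight} J. Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics 288, Springer, 2021.

\bibitem{vo} C. Voisin, \emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill-Noether-Petri}, Acta Math. 168 (1992), 249--272.

\bibitem{wa} X. Wang, \emph{Balance point and stability of vector bundles over a projective manifold}, Math. Res. Lett. 9 (2002), 393--411.

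\bibitem{wzz} Y. Wu, H. Zhang and X. Zhu, \emph{Degenerating hyperbolic surfaces and spectral gaps for large genus}, arXiv:2201.03056.

\end{thebibliography}

\end{document}
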